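\documentclass[12pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{claim}{Claim}
\newtheorem{openproblem}{Open Problem}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\et}{\mathbf{t}}
\newcommand{\Lip}{\operatorname{Lip}}

\begin{document}

\title{Kraichnan flows are classified by a splitting measure}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The Kraichnan model describes particles carried by a Gaussian velocity field
which is white in time and rough in space. When the field is moderately
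compressible, two particles can meet, and the equation of motion does not say
what they do next. They may coalesce or they may part at once, and Le Jan and
Raimond built a stochastic flow for each choice. Gaw\k{e}dzki and Horvai found
that a pair can also be sticky. They asked for a construction of the
corresponding motions of $n$ particles, and whether the amount of glue between
two particles is the only parameter of such a flow.

We construct the sticky flows and show that the glue is not their only
parameter. In fact we list all translation invariant flows of the model. Apart
from the one in which particles part at once, they are indexed by a finite
measure on $[0,1]$, which governs how a lump of mass breaks in two.
\end{abstract}

\section{Introduction}

The subject of this paper is the \emph{Kraichnan model} of turbulent transport
\cite{kraichnan}, viewed within the theory of stochastic flows of Le Jan and
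Raimond \cite{ljr-integration,ljr-flows}. Informally, particles in $\R^d$ obey
\[
dX_i(t)=V(dt,X_i(t)),
\]
where $V$ is an isotropic Gaussian field, white in time, whose increments over
a small distance $r$ have variance of order $r^\xi$. Here $0<\xi<2$, so $V$ is
not Lipschitz. A second parameter $\wp\in[0,1]$, the compressibility, is the
share of the gradient part of $V$. By a \emph{Kraichnan flow} we mean a
consistent, translation invariant, Markovian way of solving this equation for
every number of particles.

Gaw\k{e}dzki and Vergassola \cite{gawedzki-vergassola} discovered that the
behavior of the particles changes with $\wp$. The work of E and Vanden-Eijnden
\cite{e-vanden-eijnden} and of Le Jan and Raimond \cite{ljr-integration}
separated three phases. For weak compressibility distinct particles never meet.
For strong compressibility they can meet and are then unable to part. In both
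phases the flow is unique \cite{ljr-flows}. In the \emph{intermediate phase}
\begin{equation}\label{eq:phase}
\frac{d-2+\xi}{2\xi}<\wp<\frac{d}{\xi^2},
\end{equation}
which occurs in dimensions $1$, $2$ and $3$, particles can both meet and part.
Le Jan and Raimond constructed two flows there. One is the \emph{coalescing
flow}. The other is the \emph{Wiener flow}, the only solution which is a
function of $V$, and in it particles part instantly.

Gaw\k{e}dzki and Horvai \cite{gawedzki-horvai} studied a single pair when
viscosity and molecular diffusion vanish at suitably tuned rates. They found a
third behavior, in which the two particles do part but spend a positive amount
of time together, measured by a ``glue'' parameter. They left open the
construction of the matching motions of $n$ particles, and the question whether
the glue is the only parameter of a flow.

To our knowledge, the progress since has concerned the degenerate case $d=1$,
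$\xi=0$. There distinct particles are independent Brownian motions and the
coalescing flow is the Brownian web. Le Jan and Raimond \cite{ljr-sticky} built
a family of sticky flows in that case by means of Dirichlet forms. Howitt and
Warren \cite{howitt-warren} found a larger family, indexed by a measure on
$[0,1]$. Schertzer, Sun and Swart \cite{schertzer-sun-swart} realized these
flows inside the Brownian web and net, and Warren \cite{warren} obtained one of
them from a simplified version of the limit in \cite{gawedzki-horvai}. These
works rely on the order of the line or on the independence of distinct
particles. In the Kraichnan model all particles are correlated, and for $d\ge2$
there is no order.

Let $\mathcal M_1$ be the set of finite measures on $[0,1]$. For $d\ge2$ let
$\mathcal M_d$ consist of those which are invariant under $q\mapsto1-q$. We
assume \eqref{eq:phase} throughout, and prove:

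\begin{theorem}\label{thm:main}
There is a bijection $\nu\mapsto K^\nu$ from $\mathcal M_d$ onto the set of all
Kraichnan flows other than the Wiener flow. The flow $K^0$ is the coalescing
flow. For $\nu\ne0$ the pairs in $K^\nu$ are sticky, with glue
$1/(2\nu([0,1]))$.
\end{theorem}

Loosely, a lump of mass in $K^\nu$ breaks into fractions $q$ and $1-q$ with
intensity $\nu(dq)/(q(1-q))$, and never breaks into three. The second question
of Gaw\k{e}dzki and Horvai has the following precise answer.

\begin{theorem}\label{thm:moments}
Let $\nu,\nu'\in\mathcal M_d$ and $n\ge2$. The motions of $n$ particles in
$K^\nu$ and in $K^{\nu'}$ have the same law if and only if $\nu$ and $\nu'$ have
the same moments of orders $0,\dots,n-2$. In particular, for $d=2,3$ a positive
finite glue determines the motion of three particles but not that of four.
\end{theorem}

Our method comes from the proof by Ellis and Feldheim \cite{ellis-feldheim} that
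the Brownian web is a two-dimensional black noise. They perturb a trajectory of
a coalescing flow many times, each time over a distance $\epsilon$ and by means
of an independent noise, and they let coalescence repair the damage. A
martingale bounds the probability that one excursion of the error becomes
macroscopic. This is negligible next to the probability of another kind of
excursion, so the perturbation leaves no trace.

We perturb the coalescing Kraichnan flow in the same spirit, but just often
enough for a trace to remain. Excursions in which a lump breaks in two survive
in the limit. By comparison those which produce three pieces are negligible. The
harder point is that \emph{every} flow with some glue is such a perturbation of
the coalescing flow, and the same comparison of excursions yields this too.

Three other ingredients are borrowed. The encoding of splitting rates by a
measure is that of Howitt and Warren. The coupling of an arbitrary flow with the
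coalescing one is due to Le Jan and Raimond. The oscillation argument in Section
\ref{subsec:proofs} is modeled on Krylov's boundary estimate (see
\cite[Theorem 9.31]{gilbarg-trudinger}).

Section \ref{sec:definition} contains the definitions. In Section
\ref{sec:building} we introduce the perturbed process and reduce the
construction of $K^\nu$ to a convergence lemma, which is proved in Section
\ref{sec:convergence}. In Section \ref{sec:recovering} we show that there are no
other sticky flows. Section \ref{sec:conclusions} deals with flows without glue
and completes the proofs of both theorems. Some questions which remain are
collected in Section \ref{sec:open}.

\section{Definition of Kraichnan flows}
\label{sec:definition}

Write $\Pi_k$ for the orthogonal projection of $\R^d$ onto the line through $k$.
As in \cite{ljr-integration}, the spatial covariance of the velocity is
\[
Q(x)=c\int_{\R^d}\frac{e^{ik\cdot x}}{(1+|k|^2)^{(d+\xi)/2}}
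\Big(\wp\,\Pi_k+\frac{1-\wp}{d-1}(I-\Pi_k)\Big)\,dk,
\]
with $c$ chosen so that $Q(0)=I$. When $d=1$ we take $\wp=1$ and drop the second
term. Put
\[
\gamma=2-\frac{d+\xi}{1+\wp\xi}.
\]
Then \eqref{eq:phase} reads $0<\gamma<2-\xi$. Note that $\gamma\le1$ and
$\wp>0$. The letters $c,C$ denote positive constants which may change from line
to line, and $\|\cdot\|$ is the supremum norm.

We use two properties of $Q$. The first is standard
\cite{gawedzki-vergassola,ljr-integration}. The function $Q$ is smooth away from
$0$, and with $r=|x|$,
\begin{equation}\label{eq:structure}
\begin{gathered}
I-Q(x)=a_L(r)\Pi_x+a_N(r)(I-\Pi_x),\\
a_L(r)=\alpha_Lr^\xi+O(r^2),\qquad a_N(r)=\alpha_Nr^\xi+O(r^2),
\end{gathered}
\end{equation}
where $\alpha_L,\alpha_N>0$ and $(d-1)\alpha_N=(1-\gamma)\alpha_L$. For $d=1$
the function $a_N$ plays no role.

The second is ellipticity. If $(x_1,\dots,x_n)$ ranges over a compact set of
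configurations of distinct points, then for $0<r\le1$ and $v_i\in\R^d$,
\begin{equation}\label{eq:elliptic}
\sum_{i,j}v_i\cdot Q(rx_i-rx_j)v_j\ge c\,r^\xi\sum_i|v_i|^2 .
\end{equation}
To see this, keep only the gradient part and the frequencies
$1/r\le|k|\le2/r$. What remains is at least
$cr^\xi\int_{1\le|k|\le2}|\sum_j(v_j\cdot k)e^{ik\cdot x_j}|^2dk$. An exponential
polynomial with distinct frequencies vanishes on an open set only if its
coefficients vanish, so compactness gives \eqref{eq:elliptic}.

\begin{definition}\label{def:flow}
A \emph{Kraichnan flow} is a sequence of conservative Feller processes
$X=(X_1,\dots,X_n)$ on $(\R^d)^n$, $n\ge1$, called its $n$-point motions, such
that
\begin{enumerate}[(a)]
\item any $k$ of the $n$ coordinates, listed in any order, form the $k$-point
motion;
\item the transition probabilities commute with translations of $\R^d$;
\item the $n$-point motion solves the martingale problem on $C_c^\infty$ for
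\[
L_n=\frac12\sum_{i,j=1}^n\sum_{a,b=1}^d
Q_{ab}(x_i-x_j)\,\partial_{x_i^a}\partial_{x_j^b}.
\]
\end{enumerate}
\end{definition}

Each $X_i$ is thus a standard Brownian motion. The equivalent description by
random kernels is recalled in Section \ref{sec:conclusions}. We write
$\et_\lambda$ for an independent exponential time of rate $\lambda$, and
$U_\lambda f(x)=\lambda^{-1}\E_xf(X(\et_\lambda))$ for the resolvent of the
$n$-point motion. The \emph{diagonal} $\Delta$ is the set of configurations in
which all particles are at one point.

\subsection{The distance between two particles}

Let $Z=X_1-X_2$, and let $T_\rho$ be the first time at which $|Z|=\rho$. Until
$T_0$ the process $|Z|$ is the diffusion with generator
\[
a_L(r)\frac{d^2}{dr^2}+\frac{(d-1)a_N(r)}{r}\frac{d}{dr}
=\frac{d}{dm}\frac{d}{ds},\qquad m(dr)=\frac{dr}{a_L(r)s'(r)} .
\]
The scale function $s$ is increasing and concave. By \eqref{eq:structure} we can
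normalize it so that $s(r)\sim r^\gamma$ as $r\to0$. Then
$m(\rho):=m((0,\rho))$ is of order $\rho^{2-\xi-\gamma}$ for small $\rho$. For
$r\le\rho$,
\begin{equation}\label{eq:exit}
\P_r(T_\rho<T_0)=\frac{s(r)}{s(\rho)},\qquad
\E_r[T_0\wedge T_\rho]\le s(r)\,m(\rho),
\end{equation}
the second bound holding because the Green function is at most $s(r)$.

Put $w_\lambda(r)=\E_r\int_0^{T_0}e^{-\lambda t}dt$. Since
$\frac{d}{dm}\frac{d}{ds}w_\lambda=\lambda w_\lambda-1\le0$, this is a concave
function of $s(r)$. Therefore
\[
\kappa(\lambda):=\lim_{r\to0}\frac{w_\lambda(r)}{s(r)}
=\sup_{r>0}\frac{w_\lambda(r)}{s(r)}>0 .
\]
By \eqref{eq:exit}, $\kappa(\lambda)\le m(\rho)+1/(\lambda s(\rho))$ for every
$\rho$. So $\kappa(\lambda)$ is finite, and
\begin{equation}\label{eq:kappa}
\kappa(\lambda)\to0\quad\text{as }\lambda\to\infty .
\end{equation}

In any Kraichnan flow $Z$ is strong Markov, and the law of $|Z|$ up to $T_0$
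depends only on $|Z(0)|$. Hence $|Z|$ is a diffusion on $[0,\infty)$. By the
classification of one-dimensional diffusions \cite[Chapter VII]{revuz-yor},
either $0$ is absorbing, or the law of $|Z|$ is determined by the mass
$m(\{0\})\in[0,\infty)$ of its speed measure. This mass is the \emph{glue}, and
we declare it infinite in the absorbing case. We call its reciprocal
$\theta\in[0,\infty]$ the \emph{separation rate}.

If $\theta<\infty$ then $s(|Z(t)|)-\theta\int_0^t\one\{Z(u)=0\}du$ is a local
martingale. Two consequences are
\begin{equation}\label{eq:sticky}
\E_0\,s(|Z(t)|)\le\theta t,\qquad
\P_0(Z(\et_\lambda)\ne0)=\frac{\theta\kappa(\lambda)}{1+\theta\kappa(\lambda)} .
\end{equation}
The first follows from Fatou's lemma. For the second, It\^o's formula applied to
$e^{-\lambda t}w_\lambda(|Z(t)|)$ gives
$\P_0(Z(\et_\lambda)\ne0)=\theta\kappa(\lambda)\P_0(Z(\et_\lambda)=0)$. If
$\theta=\infty$ then $Z(\et_\lambda)\neq0$ almost surely.

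\subsection{The coalescing flow}

While the particles are distinct, $L_n$ is elliptic with smooth bounded
coefficients. Its martingale problem therefore has a unique solution up to the
first meeting. Merging the particles which meet and repeating, we obtain the
coalescing flow \cite{harris,ljr-flows}. We denote its resolvents by
$U^0_\lambda$. In this flow each $s(|X_i-X_j|)$ is a nonnegative local
martingale.

Since $s$ is concave,
\[
\varrho(x,y)=\sum_{i=1}^ns(|x_i-y_i|)
\]
is a metric on $(\R^d)^n$. Lipschitz constants, written $\Lip$, always refer to
this metric. The next lemma expresses the repair of small errors by coalescence.

\begin{lemma}\label{lem:lipschitz}
For bounded measurable $f$ we have
$\Lip(U^0_\lambda f)\le2\kappa(\lambda)\|f\|$ and
$\Lip(U^0_\lambda f)\le\Lip(f)/\lambda$.
\end{lemma}

\begin{proof}
Run the coalescing $2n$-point motion $(X,Y)$ from $(x,y)$. We have $f(X)=f(Y)$
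as soon as each $X_i$ has met $Y_i$. Hence
$|U^0_\lambda f(x)-U^0_\lambda f(y)|\le2\|f\|\sum_iw_\lambda(|x_i-y_i|)$, which
gives the first bound. The second holds because $\varrho(X,Y)$ is a
supermartingale.
\end{proof}

\section{Building sticky flows from the coalescing flow}
\label{sec:building}

Fix a finite measure $\nu$ on $[0,1]$, of total mass $|\nu|$. For $k,l\ge1$ put
\[
\nu_{k,l}=\int q^{k-1}(1-q)^{l-1}\,\nu(dq),\qquad
\bar\nu_{k,l}=\begin{cases}\nu_{k,l}&\text{if }d=1,\\
\nu_{k,l}+\nu_{l,k}&\text{if }d\ge2,\end{cases}
\]
with $0^0=1$. Let $E_{k,l}$ be the set of configurations of $k+l$ particles in
which the first $k$ are at one point and the last $l$ are at another. If $d=1$
we also require the first point to be to the right of the second.

\begin{theorem}\label{thm:existence}
There is a Kraichnan flow $K^\nu$ such that, for $k+l$ particles started at one
point,
\[
\lim_{\lambda\to\infty}\frac{\P(X(\et_\lambda)\in E_{k,l})}{\kappa(\lambda)}
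=\bar\nu_{k,l}.
\]
\end{theorem}

One would like to follow the coalescing flow until a lump breaks, and then
follow it again from the pieces. This cannot be done literally, since a sticky
pair has no first excursion away from $0$. Instead we break lumps by hand, over
a distance $\epsilon$, and send $\epsilon$ to $0$.

\subsection{The perturbed process}

By \eqref{eq:exit}, a break of size $\epsilon$ becomes macroscopic with
probability of order $s(\epsilon)$. We therefore make breaks at a rate of order
$1/s(\epsilon)$. For $1\le k\le n$ let
\[
p^+_{n,k}=\int_{[0,\frac12]}q^{k-1}(1-q)^{n-k-1}\nu(dq),\quad
p^-_{n,k}=\int_{(\frac12,1]}(1-q)^{k-1}q^{n-k-1}\nu(dq).
\]
These numbers are at most $2|\nu|$. Let $e_1$ be the first coordinate vector.

\begin{definition}
The \emph{perturbed process} of $n$ particles follows the coalescing flow,
except for the following jumps, which are triggered by independent Poisson
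clocks. For each choice of sign:
\begin{itemize}
\item for each nonempty $A\subseteq\{1,\dots,n\}$, the particles in $A$ jump by
$\pm\epsilon e_1$ at rate $p^\pm_{n,|A|}/s(\epsilon)$;
\item all $n$ particles jump by $\mp\epsilon e_1$ at rate
$p^\pm_{1,1}/s(\epsilon)$.
\end{itemize}
\end{definition}

Since $p^\pm_{n,k}=p^\pm_{n+1,k}+p^\pm_{n+1,k+1}$, the perturbed processes
satisfy (a) of Definition \ref{def:flow}. They clearly satisfy (b). Thanks to
the jumps of the second kind, each particle jumps by $\epsilon e_1$ and by
$-\epsilon e_1$ at the same rate.

Let $J_\epsilon$ be the generator of the jumps. A jump has $\varrho$-length at
most $ns(\epsilon)$, so $\|J_\epsilon g\|\le C_n|\nu|\Lip(g)$. By Lemma
\ref{lem:lipschitz},
\begin{equation}\label{eq:small}
\|J_\epsilon U^0_\lambda f\|\le2C_n|\nu|\kappa(\lambda)\|f\|
\qquad\text{for all }\epsilon>0 .
\end{equation}

\begin{lemma}\label{lem:convergence}
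For each $n$, $\lambda$ and $x$, the signed measures
$J_\epsilon U^0_\lambda(x,\cdot)$ converge in total variation, as
$\epsilon\to0$, to a limit $N^\nu_\lambda(x,\cdot)$. For $x\in\Delta$ we have
$N^\nu_\lambda(x,E_{k,l})=\bar\nu_{k,l}\kappa(\lambda)$.
\end{lemma}

Theorem \ref{thm:existence} follows from this lemma.

\begin{proof}[Proof of Theorem \ref{thm:existence}]
Fix $n$. By \eqref{eq:kappa} we may take $\lambda$ so large that the factor in
\eqref{eq:small} is at most $1/2$. The resolvent of the perturbed process
satisfies
$U^\epsilon_\lambda=U^0_\lambda+U^\epsilon_\lambda J_\epsilon U^0_\lambda$, so it
equals $U^0_\lambda\sum_{j\ge0}(J_\epsilon U^0_\lambda)^j$. By Lemma
\ref{lem:convergence} and dominated convergence, $U^\epsilon_\lambda(x,\cdot)$
converges in total variation to $U^\nu_\lambda(x,\cdot)$, where
\begin{equation}\label{eq:series}
U^\nu_\lambda=U^0_\lambda\sum_{j\ge0}(N^\nu_\lambda)^j .
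\end{equation}
Consequently the $\lambda U^\nu_\lambda$ are Markov kernels, and they inherit the
resolvent equation, consistency and translation invariance.

By Lemma \ref{lem:lipschitz}, $U^\nu_\lambda f$ is continuous. Under
$\lambda U^\nu_\lambda(x,\cdot)$ the law of the displacement of each particle
does not depend on $x$, so $U^\nu_\lambda$ preserves $C_0$. For $f\in C_0$ we
have $\lambda U^0_\lambda f\to f$ uniformly, because the particles are Brownian
motions. Moreover
$\|\lambda U^\nu_\lambda f-\lambda U^0_\lambda f\|\le C\kappa(\lambda)\|f\|\to0$.
By the Hille--Yosida theorem, $U^\nu_\lambda$ is the resolvent of a conservative
Feller process. These processes satisfy (a) and (b).

Let $\varphi\in C_c^\infty$ and $f=(\lambda-L_n)\varphi$, so that
$U^0_\lambda f=\varphi$. The jumps have mean zero, whence
$J_\epsilon\varphi=O(\epsilon^2/s(\epsilon))\to0$. Thus $N^\nu_\lambda f=0$ and
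$U^\nu_\lambda f=\varphi$. This proves (c).

Finally let $x\in\Delta$. The coalescing motion never leaves $\Delta$, so the
term $j=0$ of \eqref{eq:series} gives no mass to $E_{k,l}$. The term $j=1$ is
given by Lemma \ref{lem:convergence}, and we get
$\lambda U^\nu_\lambda(x,E_{k,l})=\bar\nu_{k,l}\kappa(\lambda)+O(\kappa(\lambda)^2)$.
\end{proof}

\section{Convergence of the perturbed process}
\label{sec:convergence}

We obtain Lemma \ref{lem:convergence} from a first order expansion of
$U^0_\lambda f$ near a configuration $x$. Both $x$ and $\lambda$ are fixed in
this section, and constants may depend on them.

A \emph{cluster} is a maximal set of labels which have the same position in $x$.
Its \emph{leader} is its smallest label. For any configuration $y$, let $\bar y$
be obtained from $y$ by moving each particle to the position in $y$ of the leader
of its cluster. Call $y$ \emph{binary} if each cluster occupies at most two
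points in $y$.

A \emph{splitting} is an ordered pair $(A,B)$ of nonempty sets which partition a
cluster. For disjoint nonempty sets of labels define
\[
\psi_{A,B}(y)=\min_{i\in A,\ j\in B}\chi(y_i-y_j),\qquad
\chi(z)=\begin{cases}s(z^+)&\text{if }d=1,\\ s(|z|)/2&\text{if }d\ge2.\end{cases}
\]
These functions are Lipschitz. Suppose that $(A,B)$ is a splitting, and that in
$y$ the sets $A$ and $B$ sit at two points a distance $r$ apart, with $A$ on the
right if $d=1$. If $d=1$ then $\psi_{A,B}(y)=s(r)$. If $d\ge2$ then
$\psi_{A,B}(y)=\psi_{B,A}(y)=s(r)/2$. In both cases $\psi$ vanishes at $y$ for
all other splittings of this cluster.

\begin{lemma}\label{lem:expansion}
Let $f$ be measurable with $\|f\|\le1$, and let $g=U^0_\lambda f$. There are
numbers $\partial_{A,B}g(x)$, symmetric in $A$ and $B$ when $d\ge2$, such that
\[
g(y)-g(\bar y)=\sum_{(A,B)}\psi_{A,B}(y)\,\partial_{A,B}g(x)
+o\big(\varrho(y,\bar y)\big)
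\]
as $y\to x$ through binary configurations, uniformly in $f$. The sum is over all
splittings.
\end{lemma}

The proof is postponed to Section \ref{subsec:excursions}.

\begin{proof}[Proof of Lemma \ref{lem:convergence}]
Take $f$ and $g$ as above. A jump from $x$ leads to a binary configuration $y$
with $\varrho(y,\bar y)\le ns(\epsilon)$. Write
\[
g(y)-g(x)=[g(y)-g(\bar y)]+[g(\bar y)-g(x)].
\]

Consider the second bracket. On configurations with the same clusters as $x$,
regard $g$ as a function of the positions of the leaders. Near $x$ it solves an
elliptic equation with smooth coefficients, whose right-hand side $\lambda g-f$
is bounded by $2$. By the interior $W^{2,p}$ estimate
\cite[Theorem 9.11]{gilbarg-trudinger}, its $C^{1,1/2}$ norm near $x$ is bounded
uniformly in $f$. The jumps of each leader have mean zero. Hence the second
bracket contributes $O(\epsilon^{3/2}/s(\epsilon))$ to $J_\epsilon g(x)$, and
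this tends to $0$ because $\gamma\le1$.

To the first bracket we apply Lemma \ref{lem:expansion}. Let $(A,B)$ be a
splitting with $|A|=k$ and $|B|=l$. By consistency, the jumps which displace $A$
by $\epsilon e_1$ relative to $B$ have total rate
$(p^+_{k+l,k}+p^-_{k+l,l})/s(\epsilon)=\nu_{k,l}/s(\epsilon)$. Therefore
$J_\epsilon g(x)$ converges, uniformly in $f$, to
\begin{equation}\label{eq:N}
N^\nu_\lambda f(x)=\sum_{(A,B)}\nu_{|A|,|B|}\,\partial_{A,B}g(x).
\end{equation}
Uniformity in $f$ is the same as convergence in total variation.

Now let $x\in\Delta$ and $f=\one_{E_{k,l}}$. Then $g=0$ on $\Delta$. If $y$
occupies two points a distance $r$ apart, then $g(y)=w_\lambda(r)$ for
$y\in E_{k,l}$, and $g(y)=0$ otherwise. So
$\partial_{A,B}g(x)=\kappa(\lambda)$ for $A=\{1,\dots,k\}$, and also for the
reversed splitting if $d\ge2$. The other coefficients vanish.
\end{proof}

\subsection{Excursions of the coalescing flow}
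\label{subsec:excursions}

Start the coalescing flow from a slightly broken configuration. Usually the
pieces rejoin at once. The first lemma below says that a single break has an
effect proportional to $s(r)$, where $r$ is its size. The other two say that
excursions involving two surviving breaks are negligible in comparison. The last
one will be needed only in Section \ref{sec:recovering}.

\begin{lemma}\label{lem:one-pair}
Fix a splitting $(A,B)$. Let $y\to x$ through configurations in which $A$ and
$B$ sit at two points a distance $r>0$ apart, with $A$ on the right if $d=1$,
and every other cluster sits at one point. Then $(g(y)-g(\bar y))/s(r)$
converges, uniformly over $g=U^0_\lambda f$ with $\|f\|\le1$.
\end{lemma}

\begin{lemma}\label{lem:two-pairs}
For four coalescing particles put $S=s(|X_1-X_2|)$ and $S'=s(|X_3-X_4|)$. Let
their starting configuration tend to $(p,p,p',p')$, where $p\ne p'$. Then
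\[
\E\int_0^\infty e^{-\lambda t}\one\{S_t>0,\ S'_t>0\}\,dt=o(S_0+S'_0).
\]
\end{lemma}

For a configuration of three particles define
\[
H(y)=\sum_{i<j}s(|y_i-y_j|),\qquad \mu(y)=1\wedge\min_{i<j}s(|y_i-y_j|).
\]

\begin{lemma}\label{lem:triple}
$U^0_\lambda\mu(y)=o(H(y))$ as $H(y)\to0$.
\end{lemma}

These three lemmas are proved in Section \ref{subsec:proofs}.

\begin{proof}[Proof of Lemma \ref{lem:expansion}]
Define $\partial_{A,B}g(x)$ as the limit in Lemma \ref{lem:one-pair}. For a
binary $y$ and a cluster $I$, let $y^I$ agree with $y$ on $I$ and with $\bar y$
elsewhere. By that lemma, $\sum_I[g(y^I)-g(\bar y)]$ has the required expansion.

It remains to compare this sum with $g(y)-g(\bar y)$. Let $X$ be the coalescing
motion from $y$. Then $\bar X$ and $X^I$ are coalescing motions from $\bar y$ and
$y^I$. The quantity
\[
f(X(t))-f(\bar X(t))-\sum_I\big[f(X^I(t))-f(\bar X(t))\big]
\]
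is bounded, and it vanishes unless at least two clusters are still broken at
time $t$. By Lemma \ref{lem:two-pairs}, its expected integral against
$e^{-\lambda t}dt$ is $o(\varrho(y,\bar y))$.
\end{proof}

\subsection{Proofs of the excursion lemmas}
\label{subsec:proofs}

\begin{proof}[Proof of Lemma \ref{lem:one-pair}]
Describe $y$ by coordinates $(w,z)$. Here $w$ lists the positions of all the
leaders, and $z$ is the position of the leaderless part of $A\cup B$ relative to
the leader of $A\cup B$. Thus $x$ corresponds to a point $(w_0,0)$. The variable
$z$ ranges over one connected component of $\R^d\setminus\{0\}$, and all sets
below are restricted to this component and to $z=0$. Put
$G(w,z)=g(y)-g(\bar y)$. Lemma \ref{lem:lipschitz} gives $|G|\le Cs(|z|)$.

Let $D_\delta=\{|w-w_0|\le\delta,\ 0<|z|\le\delta\}$, with $\delta$ so small that
different clusters stay apart there. Let $\omega(\delta)$ be the supremum over
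$f$ of the oscillation of $G/s(|z|)$ on $D_\delta$. It is finite and
nondecreasing in $\delta$. We must show that $\omega(0+)=0$.

Let $(W,Z)$ be the coalescing motion in these coordinates. Both
$g(X)+\int(f-\lambda g)(X)\,dt$ and its analogue for $\bar X$ are martingales,
and $|f-\lambda g|\le2$. Hence, for a stopping time $\sigma$ not later than the
exit from $D_\delta$,
\begin{equation}\label{eq:almost-harmonic}
|G(w,z)-\E\,G(W_\sigma,Z_\sigma)|\le4\,\E\sigma .
\end{equation}
The same holds if a multiple of $s(|z|)$ is added to $G$.

Take $\rho$ small and put $\tau=\rho^{2-\xi}$, so that
$s(\rho)m(\rho)\le C\tau$. For a constant $M$ consider the set
\[
\Gamma=\{|w-w_0|\le(M+1)\sqrt\tau,\ |z|=\rho\}.
\]

\begin{claim}\label{cl:exit}
One can choose $M$, independently of $\rho$, so that the following holds. Start
with $|w-w_0|\le\sqrt\tau$ and $0<|z|<\rho$, and let $\sigma$ be the exit time
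from $\{|w-w_0|<(M+1)\sqrt\tau,\ 0<|z|<\rho\}$. Then
\[
\E\sigma\le C\tau\frac{s(|z|)}{s(\rho)},\qquad
\P\big((W_\sigma,Z_\sigma)\in\Gamma\big)\ge\frac{s(|z|)}{2s(\rho)} .
\]
\end{claim}

The first bound comes from \eqref{eq:exit}. The leaders are Brownian motions, so
$\E|W_\sigma-w|^2\le nd\,\E\sigma$. The probability $\pi$ that
$|W_\sigma-w_0|=(M+1)\sqrt\tau$ is therefore at most $CM^{-2}s(|z|)/s(\rho)$. On
the other hand,
\[
s(|z|)=\E\,s(|Z_\sigma|)\le s(\rho)\big[\P((W_\sigma,Z_\sigma)\in\Gamma)+\pi\big].
\]
Claim \ref{cl:exit} follows by taking $M$ large.

\begin{claim}\label{cl:harnack}
There are $c,C$, independent of $\delta$, such that for all small $\rho$, every
bounded measurable $v\ge0$ on $D_\delta$ which satisfies
\eqref{eq:almost-harmonic} obeys $\inf_\Gamma v\ge c\sup_\Gamma v-C\tau$.
\end{claim}

For small $\rho$ the domain
\[
O=\{|w-w_0|<(M+2)\sqrt\tau,\ \rho/2<|z|<2\rho\}
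\]
has its closure in $D_\delta$. It is connected; this is where the restriction on
the sign of $z$ is needed for $d=1$. Rescale $w-w_0$ by $\sqrt\tau$, $z$ by
$\rho$, and time by $\tau$. Then $O$ and $\Gamma$ no longer depend on $\rho$.

In the covariance matrix of the rescaled motion, the $w$-block is uniformly
elliptic by \eqref{eq:elliptic} with $r=1$. The $z$-block is
$2\rho^{-\xi}(I-Q(z))$, which is bounded and uniformly elliptic by
\eqref{eq:structure}. The mixed entries have the form
$\rho^{-\xi/2}(Q(u+z)-Q(u))$, where $u$ is either $0$ or the difference of two
leaders' positions. They are $O(\rho^{\xi/2}+\rho^{1-\xi/2})$. So for small
$\rho$ the rescaled generator is uniformly elliptic, with constants independent
of $\rho$, and it has no drift.

Let $\tilde v$ be the expected value of $v$ at the exit from $O$. It is
nonnegative and harmonic in $O$. The Krylov--Safonov Harnack inequality
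\cite[Corollary 9.25]{gilbarg-trudinger}, whose constant depends only on the
geometry and the ellipticity bounds, gives
$\inf_\Gamma\tilde v\ge c\sup_\Gamma\tilde v$. By \eqref{eq:exit} and
\eqref{eq:almost-harmonic}, $|v-\tilde v|\le C\tau$. This proves Claim
\ref{cl:harnack}.

Now let $a$ and $b$ be the infimum and supremum of $G/s(|z|)$ on $D_\delta$. The
functions $G-as(|z|)$ and $bs(|z|)-G$ are nonnegative, and their sum on $\Gamma$
is $(b-a)s(\rho)$. By Claim \ref{cl:harnack} one of them, call it $v$, satisfies
$\inf_\Gamma v\ge\frac c2(b-a)s(\rho)-C\tau$. By Claim \ref{cl:exit} and
\eqref{eq:almost-harmonic},
\[
\frac{v(w,z)}{s(|z|)}\ge\frac c4(b-a)-\frac{C\tau}{s(\rho)}
\qquad\text{for }|w-w_0|\le\sqrt\tau,\ 0<|z|<\rho .
\]
It follows that $\omega(0+)\le(1-c/4)\omega(\delta)+C\tau/s(\rho)$. The last term
is of order $\rho^{2-\xi-\gamma}$. Letting $\rho\to0$ and then $\delta\to0$ we
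get $\omega(0+)=0$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:two-pairs}]
Fix $t_0>0$. The times before $t_0$ contribute at most
$e\,\kappa(1/t_0)S_0$. By the Markov property, the later times contribute at
most $\kappa(\lambda)\E[S_{t_0}\wedge S'_{t_0}]$. In view of \eqref{eq:kappa} it
suffices to show that this expectation is $o(S_0+S'_0)$ for each $t_0$.

Let $\sigma$ be the minimum of $t_0$ and the first time at which some particle
is at distance $|p-p'|/4$ from its limiting starting point. Before $\sigma$, the
covariation rate of $X_1-X_2$ and $X_3-X_4$ is a mixed second difference of $Q$,
taken in a convex region where $Q$ is smooth. So it is
$O(|X_1-X_2|\,|X_3-X_4|)$. Concavity gives $rs'(r)\le s(r)$, and hence
$|d\langle S,S'\rangle|\le CSS'\,dt$. Therefore
$\E[S_\sigma S'_\sigma]\le e^{Ct_0}S_0S'_0$.

The process $S\wedge S'$ is a supermartingale. By the Cauchy--Schwarz
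inequality,
\[
\E[S_{t_0}\wedge S'_{t_0}]\le\E[S_\sigma\wedge S'_\sigma]
\le\big(e^{Ct_0}S_0S'_0\big)^{1/2}\,\P(S_\sigma>0)^{1/2}.
\]
The meeting time of $X_1$ and $X_2$ tends to $0$ in probability, while $\sigma$
is bounded away from $0$ in probability. So the last factor tends to $0$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:triple}]
Let $\zeta$ be the first time at which two of the three particles meet, and let
$\sigma_a$ be the first time at which $H(X)=a$. The supermartingale $H(X)$ grows
by a factor $7$ with probability at most $1/7$. We show that doing so without a
meeting is strictly less likely.

\begin{claim}\label{cl:gain}
There are $c,a_0>0$ such that $\P_y(\sigma_{7a}<\zeta)\le(1-c)/7$ whenever
$H(y)=a\le a_0$.
\end{claim}

We may assume that the three points are distinct. Let $r$ be their diameter, so
that $s(r)\le a\le3s(r)$. Label them so that $|y_1-y_3|=r$ and
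$|y_2-y_1|\le|y_2-y_3|$. We force a meeting in two stages, using a small
constant $\eta$ chosen below.

The first stage is skipped if $|y_2-y_1|\le\eta r$. Otherwise consider the
deterministic path which moves $y_2$ straight towards $y_1$ until their distance
is $\eta r$. Along it $y_2$ stays at least $r/2$ from $y_3$. Rescale the
martingale $(X_2-X_1,X_3-X_1)$ by $r$ in space and $r^{2-\xi}$ in time. By
\eqref{eq:structure} and \eqref{eq:elliptic}, its covariance rate is bounded and
uniformly elliptic within $\eta/4$ of the rescaled path, uniformly in $y$. A
martingale with such bounds follows a Lipschitz path to within $\eta/4$ for unit
time with probability bounded below (the support theorem,
\cite[Section I.8]{bass}). Thus with probability at least $c(\eta)$ we reach a
configuration with
\[
|X_2-X_1|\le2\eta r,\qquad \tfrac34r\le|X_3-X_1|\le\tfrac54r,
\]
without a meeting and with diameter at most $2r$ throughout.

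In the second stage we allow a time $t_1r^{2-\xi}$. By Doob's inequality,
$X_3-X_1$ moves by $r/4$ during this time with probability at most $Ct_1$. By
\eqref{eq:exit}, particles $1$ and $2$ meet within this time, and before their
distance reaches $r/4$, except with probability $C\eta^\gamma(1+1/t_1)$. Choose
$t_1$ and then $\eta$ so that these two probabilities sum to less than $1/2$.

If both stages succeed, then $H\le3s(2r)\le6a$ up to time $\zeta$, and
$H(X(\zeta))\ge s(r/2)\ge a/6$. Optional stopping gives
\[
a\ge7a\,\P_y(\sigma_{7a}<\zeta)+\frac a6\cdot\frac{c(\eta)}2,
\]
which proves Claim \ref{cl:gain}.

Fix $a\le a_0$ and let $h=H(y)<a$. Apply the claim $k=\lfloor\log_7(a/h)\rfloor$
times. We obtain $\P_y(\sigma_a<\zeta)\le7(h/a)(1-c)^k$, which is $o(h)$ as
$h\to0$. The function $\mu(X)$ vanishes after $\zeta$, is at most $a$ before
$\sigma_a$, and never exceeds $1$. Therefore
\[
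U^0_\lambda\mu(y)\le a\kappa(\lambda)h+\lambda^{-1}\P_y(\sigma_a<\zeta).
\]
Divide by $h$, let $h\to0$, and then let $a\to0$.
\end{proof}

\section{Recovering a flow from its splitting rates}
\label{sec:recovering}

We now turn to the converse. Throughout this section $X$ is the $n$-point motion
of an arbitrary Kraichnan flow with $\theta<\infty$, and $U_\lambda$ is its
resolvent.

\begin{theorem}\label{thm:uniqueness}
Every Kraichnan flow with finite separation rate equals $K^\nu$ for some
$\nu\in\mathcal M_d$.
\end{theorem}

We treat the flow as a perturbed process. The role of a jump is played by the
discrepancy from the coalescing flow which builds up in a short exponential
time. Accordingly, $J_\epsilon$ is replaced by
\[
D_\Lambda=\Lambda^2(U_\Lambda-U^0_\Lambda),\qquad\Lambda\to\infty .
\]

To measure the discrepancy we use the coupling of Le Jan and Raimond
\cite{ljr-flows}. Initially all particles of $X$ are declared active. Whenever
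active particles are at the same point, including at time $0$, all but the one
with the smallest label become inactive and are attached to that one. Let
$X^0_i(t)$ be the position of the active particle reached from $i$ by following
attachments. Between meetings the active particles solve the martingale problem,
so $X^0$ is a coalescing motion.

By the triangle inequality, $s(|X_i(t)-X^0_i(t)|)$ is at most the sum of
$s(|X_j(t)-X_k(t)|)$ over the pairs $j<k$ which have met by time $t$. The strong
Markov property at the meeting times and \eqref{eq:sticky} give
\begin{equation}\label{eq:coupling}
\E\,\varrho(X(t),X^0(t))\le n^3\theta t .
\end{equation}

\begin{lemma}\label{lem:comparison}
For bounded Lipschitz $g$ we have $\|D_\Lambda g\|\le n^3\theta\Lip(g)$. For
bounded continuous $f$ we have, pointwise,
\begin{equation}\label{eq:duhamel}
U_\lambda f-U^0_\lambda f=\lim_{\Lambda\to\infty}U_\lambda D_\Lambda U^0_\lambda f .
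\end{equation}
\end{lemma}

\begin{proof}
Since $D_\Lambda g=\Lambda\,\E[g(X(\et_\Lambda))-g(X^0(\et_\Lambda))]$, the bound
follows from \eqref{eq:coupling}. Next let $g=U^0_\lambda f$. The resolvent
equations give
\begin{align*}
U_\lambda\Lambda(\Lambda U_\Lambda-I)g&=(\lambda U_\lambda-I)\Lambda U_\Lambda g
\ \longrightarrow\ \lambda U_\lambda g-g,\\
U_\lambda\Lambda(\Lambda U^0_\Lambda-I)g&=U_\lambda\Lambda U^0_\Lambda(\lambda g-f)
\ \longrightarrow\ \lambda U_\lambda g-U_\lambda f,
\end{align*}
by continuity of paths and bounded convergence. Subtract the second line from
the first.
\end{proof}

In the perturbed process, jumps were binary by design. Here we must prove that a
lump does not break into three.

\begin{lemma}\label{lem:no-triple}
For three particles started at one point,
$\lambda\,\E\mu(X(\et_\lambda))\to0$ as $\lambda\to\infty$.
\end{lemma}

\begin{proof}
Fix $\lambda$ and apply \eqref{eq:duhamel} with $f=\mu$ at a point $x\in\Delta$.
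The function $g=U^0_\lambda\mu$ vanishes on $\Delta$. By Lemma
\ref{lem:lipschitz} it satisfies $\Lip(g)\le1/\lambda$, so
$\|D_\Lambda g\|\le27\theta/\lambda$.

On $\Delta$ we have $D_\Lambda g=\Lambda\,\E g(X(\et_\Lambda))$, and this tends
to $0$ as $\Lambda\to\infty$. Indeed, $g$ is bounded, $g=o(H)$ by Lemma
\ref{lem:triple}, and $\Lambda\,\E H(X(\et_\Lambda))\le3\theta$ by
\eqref{eq:sticky}. Moreover $\Lambda\,\P(H(X(\et_\Lambda))>\delta)\to0$ for each
$\delta>0$, because the particles are Brownian motions.

Only the complement of $\Delta$ therefore contributes to the limit in
\eqref{eq:duhamel}. By \eqref{eq:sticky},
$U_\lambda(x,\Delta^c)\le2\theta\kappa(\lambda)/\lambda$. Hence
\[
\lambda\,\E\mu(X(\et_\lambda))=\lambda^2U_\lambda\mu(x)
\le54\,\theta^2\kappa(\lambda),
\]
and we conclude by \eqref{eq:kappa}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:uniqueness}]
Fix a configuration $x$, and use the terminology of Section
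\ref{sec:convergence}. We first observe that $X(\et_\Lambda)$ is nearly binary.

Given $y$, mark in each cluster the leader and a particle farthest from it in
$y$. Move every other particle of the cluster to the nearer of these two, and
call the result $y'$. Then $y'$ is binary and $\overline{y'}=\bar y$. The
distance by which a particle is moved is the shortest side of the triangle which
it forms with the two marked particles. So for $y$ near $x$,
$\varrho(y,y')$ is at most the sum of $\mu(y_i,y_j,y_k)$ over the triples which
lie in one cluster.

Start $X$ from $x$ and write $Y=X(\et_\Lambda)$. Let $F_\delta$ be the event that
$X$ stays within $\delta$ of $x$ up to time $\et_\Lambda$. Since the particles
are Brownian motions,
\begin{equation}\label{eq:far}
\Lambda\,\E\big[(1+|Y-x|)\one_{F_\delta^c}\big]\to0
\qquad\text{for every }\delta>0 .
\end{equation}
As $s(r)\le C(1+r)$, Lemma \ref{lem:no-triple} and \eqref{eq:far} give
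\begin{equation}\label{eq:binary}
\Lambda\,\E\varrho(Y,Y')\to0 .
\end{equation}

Next we find the measure. For a splitting with $|A|=k$ and $|B|=l$, the number
$\Lambda\,\E\psi_{A,B}(Y)$ depends only on $k$, $l$ and $\Lambda$, by consistency
and translation invariance. It lies in $[0,\theta]$ by \eqref{eq:sticky}. Choose
a sequence $\Lambda\to\infty$ along which it converges for all $k,l\ge1$, and
call the limit $c_{k,l}$.

If a cluster is the disjoint union of $A$, $B$ and $\{j\}$, then the Lipschitz
function
\[
\psi_{A,B}-\psi_{A\cup\{j\},B}-\psi_{A,B\cup\{j\}}
\]
vanishes on binary configurations. By \eqref{eq:binary},
$c_{k,l}=c_{k+1,l}+c_{k,l+1}$. These numbers are nonnegative, so the sequence
$(c_{k,1})_{k\ge1}$ is completely monotone. Hausdorff's moment theorem provides a
unique finite measure $\nu$ on $[0,1]$ with $c_{k,l}=\nu_{k,l}$. For $d\ge2$ we
have $c_{k,l}=c_{l,k}$, and thus $\nu\in\mathcal M_d$.

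Finally let $f$ be bounded and continuous, and let $g=U^0_\lambda f$. For small
$\delta$, different clusters do not meet on $F_\delta$, so there
$X^0(\et_\Lambda)=\bar Y$. By \eqref{eq:far} and \eqref{eq:binary},
\[
D_\Lambda g(x)=\Lambda\,\E\big[(g(Y')-g(\bar Y))\one_{F_\delta}\big]+o(1).
\]
Apply Lemma \ref{lem:expansion} to $Y'$. The quantity
$\Lambda\,\E[\varrho(Y',\bar Y)\one_{F_\delta}]$ is at most $n^3\theta+o(1)$, by
\eqref{eq:coupling} and \eqref{eq:binary}. So the contribution of the remainder
in that lemma can be made arbitrarily small by the choice of $\delta$. In the
main term, \eqref{eq:far} and \eqref{eq:binary} allow us to replace $Y'$ by $Y$
and to remove $F_\delta$. Thus, along our sequence,
\[
D_\Lambda g(x)\to\sum_{(A,B)}\nu_{|A|,|B|}\,\partial_{A,B}g(x)=N^\nu_\lambda f(x).
\]

This holds for every $x$, and $D_\Lambda g$ is uniformly bounded. By
\eqref{eq:duhamel} and dominated convergence,
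\[
U_\lambda=U^0_\lambda+U_\lambda N^\nu_\lambda
\]
on bounded continuous functions, and hence as an identity of kernels. For large
$\lambda$ the kernel $N^\nu_\lambda$ has norm at most $1/2$. Iterating, we find
that $U_\lambda$ is given by the series \eqref{eq:series}. So the $n$-point
motion is that of $K^\nu$, for every $n$.
\end{proof}

\section{Conclusions about the flows}
\label{sec:conclusions}

It remains to treat the case $\theta=\infty$. We quote three results of Le Jan
and Raimond \cite[Sections 2, 3 and 5]{ljr-flows}.

\begin{enumerate}[(i)]
\item Consistent families of Feller $n$-point motions correspond bijectively to
laws of stochastic flows of kernels $(K_{u,t})_{u\le t}$. The law at time $t$ of
the $n$-point motion from $x$ is
$\E[K_{0,t}(x_1,\cdot)\otimes\dots\otimes K_{0,t}(x_n,\cdot)]$.
\item The motions solve the martingale problems for the $L_n$ exactly when $K$
solves the transport equation
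\[
K_{0,t}\varphi=\varphi+\int_0^tK_{0,u}\big(V(du)\cdot\nabla\varphi\big)
+\frac12\int_0^tK_{0,u}\nabla^2\varphi\,du,\qquad\varphi\in C_c^\infty,
\]
for a centered Gaussian field $V$ which is white in time and has spatial
covariance $Q$.
\item In that case $K^W=\E[K\mid V]$ is again a flow of kernels which solves the
equation, and it is the only solution adapted to $V$.
\end{enumerate}

The flow $K^W$ is the Wiener flow. Its uniqueness implies translation
invariance, so it is a Kraichnan flow.

\begin{proposition}\label{prop:wiener}
The Wiener flow is the only Kraichnan flow with $\theta=\infty$. The flow $K^\nu$
has $\theta=2|\nu|$.
\end{proposition}

\begin{proof}
In $K^\nu$, Theorem \ref{thm:existence} gives
$\P_0(Z(\et_\lambda)\ne0)/\kappa(\lambda)\to2|\nu|$, in every dimension. This
rules out $\theta=\infty$, and \eqref{eq:sticky} then yields $\theta=2|\nu|$.

Let $K$ be any Kraichnan flow. Write $Z$ and $Z^W$ for the differences of two
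particles in $K$ and in $K^W$. With $f_k(y)=e^{ik\cdot y}$ we have
$\E|K_{0,t}f_k(x)|^2=\E_0e^{ik\cdot Z(t)}$. Integrate against the centered
Gaussian law $\mathcal G_a$ of covariance $2aI$, and use that conditional
expectation is an orthogonal projection:
\begin{equation}\label{eq:jensen}
\E_0e^{-a|Z(t)|^2}-\E_0e^{-a|Z^W(t)|^2}
=\int\E\big|K_{0,t}f_k(x)-K^W_{0,t}f_k(x)\big|^2\,\mathcal G_a(dk).
\end{equation}
Letting $a\to\infty$ gives $\P_0(Z^W(t)=0)\le\P_0(Z(t)=0)$. With $K=K^\nu$ we
obtain
\[
\P_0(Z^W(\et_\lambda)=0)\le\frac1{1+2|\nu|\kappa(\lambda)}
\]
for every $\nu$. So the left side vanishes, and $K^W$ has $\theta=\infty$.

If $K$ also has $\theta=\infty$, then $|Z|$ and $|Z^W|$ have the same law. Both
sides of \eqref{eq:jensen} vanish, and hence
$K_{0,t}(x,\cdot)=K^W_{0,t}(x,\cdot)$ almost surely for all $t$ and $x$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Proposition \ref{prop:wiener} and Theorem \ref{thm:uniqueness}, the flows
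$K^\nu$ with $\nu\in\mathcal M_d$ are exactly the Kraichnan flows other than
$K^W$, and their glue is as stated. By Theorem \ref{thm:existence}, $K^\nu$
determines the numbers $\bar\nu_{k,l}$. For $\nu\in\mathcal M_d$ these determine
all the moments of $\nu$, so the map is injective. For $\nu=0$ the series
\eqref{eq:series} reduces to $U^0_\lambda$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:moments}]
By \eqref{eq:series} and \eqref{eq:N}, the $n$-point motion of $K^\nu$ depends
only on the $\nu_{k,l}$ with $k+l\le n$. By Theorem \ref{thm:existence} and
consistency it also determines them. The corresponding polynomials
$q^{k-1}(1-q)^{l-1}$ span the polynomials of degree at most $n-2$, which proves
the first assertion.

A symmetric measure has first moment $|\nu|/2$, so for $d\ge2$ the glue fixes
the motion of three particles. For any $c>0$, the measures $c\,\delta_{1/2}$ and
$\frac c2(\delta_0+\delta_1)$ have equal masses and different second moments.
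They give the same glue and different motions of four particles.
\end{proof}

We end by justifying the picture of lumps of mass. For the flows of Howitt and
Warren the corresponding fact is proved in \cite{schertzer-sun-swart}.

\begin{proposition}
For every $\nu$, $x$ and $t>0$, the measure $K^\nu_{0,t}(x,\cdot)$ is almost
surely purely atomic.
\end{proposition}

\begin{proof}
Start particles $X_0,X_1,\dots,X_n$ at $x$. By (i), their positions at a fixed
time $u$ are distributed as conditionally independent samples from
$K^\nu_{0,u}(x,\cdot)$. So it suffices to show that $X_0(t)$ equals some other
$X_j(t)$ with probability tending to $1$ as $n\to\infty$.

Fix $h\in(0,t)$. At time $t-h$ the distance from $X_0$ to the nearest other
particle tends to $0$ in probability. By \eqref{eq:exit}, $X_0$ meets another
particle during $[t-h,t]$ with probability tending to $1$. By the strong Markov
property at the first such meeting, these two are apart at time $t$ with
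probability at most $\sup_{u\le h}\P_0(Z(u)\ne0)$.

A diffusion on $[0,\infty)$ started at $0$ is stochastically increasing in time.
So the supremum is at most
$e\,\P_0(Z(\et_{1/h})\ne0)\le e\,\theta\kappa(1/h)$, which tends to $0$ with $h$.
\end{proof}

\section{Remarks and open problems}
\label{sec:open}

Theorem \ref{thm:main} lists the possible flows, but it does not say which of
them a given regularization produces. Gaw\k{e}dzki and Horvai obtain sticky
pairs by smoothing the velocity below a viscous scale and adding a much weaker
molecular diffusion. By Theorem \ref{thm:moments}, a computation with two
particles cannot identify the limit. Warren \cite{warren} finds the splitting
rates in the simplified model with $d=1$ and $\xi=0$. We have not proved the
corresponding result for the Kraichnan model.

\begin{openproblem}
Do the $n$-point motions converge in the limit considered in
\cite{gawedzki-horvai}? If so, what is the measure $\nu$, and does it depend on
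how the velocity is smoothed?
\end{openproblem}

We did not assume rotation invariance, but translation invariance was used to
make the splitting rates independent of position. Without it one expects a
measure on $\R^d\times[0,1]$, possibly singular in the first variable. The
extreme case is that of equations whose flows can split mass only at a single
point. Le Jan and Raimond \cite{ljr-tanaka} classified such flows for Tanaka's
equation. Hajri and Raimond \cite{hajri-raimond} left the classification open
for an equation on a star graph with three or more rays.

\begin{openproblem}
Classify the solutions of the Kraichnan transport equation which are not
translation invariant.
\end{openproblem}

Finally, no $K^\nu$ is a function of the velocity field, since the Wiener flow is
the only one which is. Each therefore generates a noise strictly larger than the
white noise $V$.

\begin{openproblem}
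For which pairs $\nu,\nu'$ are the noises generated by $K^\nu$ and $K^{\nu'}$
isomorphic?
\end{openproblem}

\end{document}
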